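\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}

\title{Separation of Function Inversion and \\ Permutation Inversion with Preprocessing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1990, Yao showed that inverting a function $f:[N]\to[N]$ with $S$ bits of advice and $T$ queries requires $ST=\Omega(N\log N)$. His bound is tight for permutations. Random functions are believed to be harder, but stronger lower bounds have been obtained only for restricted classes of algorithms. In this work, we prove that every algorithm that inverts a random function with constant probability satisfies $ST=\Omega(N\log^2 N)$, whenever $N^{\gamma}\le T\le N^{1-\gamma}$ for a constant $\gamma>0$. The algorithm may be adaptive and randomized, and its advice is arbitrary. Consequently, Yao's bound is not tight for functions, and random functions need asymptotically more advice than permutations. The proof is an encoding argument that erases a logarithmic factor more entries of $f$ than Yao's does. It combines independent sets in locally bipartite graphs with a lemma on the effect of collisions on arbitrary decision trees.
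\end{abstract}

\section{Introduction}

An \emph{inverter} for a function $f:[N]\to[N]$ stores $S$ bits of advice about $f$, and later finds a preimage of a given value with $T$ queries to $f$. Hellman~\cite{Hellman80} introduced this problem to model generic attacks on ciphers. His algorithm, made rigorous by Fiat and Naor~\cite{FiatN99}, inverts a random function with $S^2T=\widetilde O(N^2)$. If $f$ is a permutation, then the same idea does much better, and achieves $ST=O(N\log N)$.

The basic lower bound is due to Yao~\cite{Yao90}, and it was extended to more parameters and settings in~\cite{GennaroT00,DeTT10,DodisGK17,CorettiDGS18}. For constant success probability and $T\le N^{1-\Omega(1)}$, it reads
\begin{equation}\label{eqn:yao}
ST=\Omega(N\log N).
\end{equation}
This settles the case of permutations. For functions, improving \eqref{eqn:yao} is a long-standing open problem~\cite{CorriganGibbsK19,ChawinHM20}, and \eqref{eqn:yao} has remained the best lower bound for arbitrary inverters (see~\cite{NaorS26} for a recent account). In particular, it was not known whether functions are any harder to invert than permutations when $T$ is polynomial in $N$. For very small $T$ they are not: Kuszmaul and Kuszmaul~\cite{KuszmaulK26} achieve $ST=O(N\log N)$ for functions when $T=O(\log N/\log\log N)$.

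There is a well-known reason to expect a difference. Hellman's algorithm covers the domain by chains obtained by iterating $f$. A random function has collisions, two chains merge when they collide, and so long chains cover few points. Barkan, Biham and Shamir~\cite{BarkanBS06} turned this observation into a lower bound for algorithms built from chains. The difficulty is that a general inverter need not contain anything that resembles a chain.

We show that collisions slow down every inverter. When $T$ and $N/T$ are both polynomially large, we prove that $ST=\Omega(N\log^2N)$, with no restriction on the advice or on the query algorithm. The improvement is a logarithmic factor, so the gap to Hellman's upper bound remains polynomial.

\subsection{Function inversion with preprocessing}

Throughout, logarithms are in base two. We call elements of the domain of $f$ \emph{points}, and elements of its range \emph{values}.

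\begin{definition}[Inverter]
An $(S,T)$-inverter consists of two computationally unbounded algorithms that share a random string. The preprocessing algorithm maps $f:[N]\to[N]$ to an $S$-bit advice string. The query algorithm receives the advice and a value $y$, adaptively queries $f$ on at most $T$ points, and outputs a point. It \emph{inverts} $y$ if the output lies in $f^{-1}(y)$.
\end{definition}

Let $f$ be uniformly random. The \emph{success probability} of an inverter is the probability that it inverts $f(x)$ for a uniformly random point $x$. Its \emph{coverage} is the probability that it inverts a uniformly random value $y\in[N]$.

\subsection{New lower bounds for arbitrary inverters}

\begin{theorem}\label{thm:main}
Let $\gamma,p>0$ be constants, and let $N^{\gamma}\le T\le N^{1-\gamma}$. Every $(S,T)$-inverter with success probability at least $p$ satisfies $ST=\Omega(N\log^2N)$.
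\end{theorem}

For example, with $T=\sqrt N$ queries, every permutation can be inverted using $O(\sqrt N\log N)$ bits of advice, while a random function requires $\Omega(\sqrt N\log^2N)$ bits. The theorem applies in particular to inverters that work for every function. It also holds when $T$ bounds the expected number of queries, since stopping after $\ceil{2T/p}$ queries leaves success probability at least $p/2$.

We derive Theorem~\ref{thm:main} from a bound that allows a wider range of parameters.

\begin{theorem}\label{thm:general}
There are absolute constants $c,N_0>0$ such that the following holds. Let $N\ge N_0$ and $0<\eps\le1$, and suppose that $L:=\min\{T,N/T\}$ is at least $(\eps^{-1}\log N)^{3000}$. Every $(S,T)$-inverter with coverage at least $\eps$ satisfies
\[
ST\ge c\cdot\eps N\log^2L .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps$ be the coverage, let $Y$ be the set of inverted values, and let $n_y=|f^{-1}(y)|$. Since $\E[n_y^2]\le2$, the Cauchy--Schwarz inequality gives
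\[
pN\le\E\Big[\sum_{y\in Y}n_y\Big]\le\sqrt{\E|Y|\cdot 2N}=N\sqrt{2\eps}.
\]
Hence $\eps\ge p^2/2$. As $L\ge N^\gamma$, Theorem~\ref{thm:general} applies for all large $N$.
\end{proof}

For constant $\eps$, Theorem~\ref{thm:general} already improves on \eqref{eqn:yao} when $T=2^{\omega(\sqrt{\log N})}$. We have made no attempt to optimize the constants.

\subsection{Relationship to restricted inverters and other models}

Table~\ref{table:compare} compares our result with earlier bounds. Corrigan-Gibbs and Kogan~\cite{CorriganGibbsK19} showed that sufficiently large improvements of \eqref{eqn:yao} would imply new circuit lower bounds. This is true even for \emph{strongly non-adaptive} inverters, whose queries depend only on $y$. For that class, Gajulapalli, Golovnev and King~\cite{GajulapalliGK24} proved that $ST=\Omega(N\log N\log T)$. For polynomial $T$, Theorem~\ref{thm:main} gives the same order of growth for all inverters. Their bound also holds for permutations, where it is false for adaptive inverters, so a different argument is needed here.

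\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
Input & Inverters & Bound & Reference\\
\midrule
permutation & arbitrary & $ST=\Theta(N\log N)$ & \cite{Hellman80,Yao90}\\
permutation or function & strongly non-adaptive & $ST=\Omega(N\log^2N)$ & \cite{GajulapalliGK24}\\
\midrule
random function & arbitrary & $S^2T=\widetilde O(N^2)$ & \cite{Hellman80,FiatN99,NaorS26}\\
random function & chain-based & $S^2T=\widetilde\Omega(N^2)$ & \cite{BarkanBS06,Sieradzki26}\\
random function & arbitrary & $ST=\Omega(N\log N)$ & \cite{Yao90,DeTT10}\\
random function & arbitrary & $ST=\Omega(N\log^2N)$ & This work\\
\bottomrule
\end{tabular}
\caption{Bounds for $T=N^\gamma$, where $\gamma>0$ is a small constant. The advice is measured in bits. The chain-based lower bounds also make assumptions about the query algorithm.}
\label{table:compare}
\end{table}

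Polynomially stronger bounds are known under other restrictions. These include linear advice and non-adaptive affine decoders~\cite{ChawinHM20}, non-adaptive inverters that output one of their queries~\cite{GolovnevGPS23}, and the chain-based model of~\cite{BarkanBS06}, which was recently generalized by Sieradzki~\cite{Sieradzki26}. On the algorithmic side, Naor and Sieradzki~\cite{NaorS26} improved Hellman's trade-off by a logarithmic factor.

\paragraph{Earlier techniques that we use.}
The overall plan is the encoding argument of~\cite{Yao90,GennaroT00,DeTT10}. We begin by fixing $f$ on frequently queried points, which is a simple form of presampling~\cite{Unruh07,CorettiDGS18}. The extra logarithm comes from Alon's extension~\cite{Alon96} of the Ajtai--Koml\'os--Szemer\'edi theorem on independent sets~\cite{AjtaiKS80}, combined with the standard removal of triangles by random sampling. Lemma~\ref{lem:detour} plays the role that the coverage bound of~\cite{BarkanBS06} plays for chains. Its proof plays many guessing games in sequence against one function, as in the multi-instance method of~\cite{Impagliazzo11,ChungGLQ20}. Alon's theorem is the only result beyond textbook facts that we use without proof.

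\section{Inverters and Decision Forests}
\label{sec:forests}

In this section, we reduce Theorem~\ref{thm:general} to a statement about decision trees without advice. Assume the hypotheses of the theorem, and set $\Lambda:=\floor{L^{1/1000}}$. Then
\begin{equation}\label{eqn:params}
\Lambda\ge\eps^{-2}\log^2N\qquad\text{and}\qquad\Lambda^{1000}\le T\le N/\Lambda^{1000}.
\end{equation}
All inequalities below are claimed for $N$, and hence $\Lambda$, larger than an absolute constant. We also fix
\[
b:=\ceil{T/\Lambda^7},\qquad \ell:=\Lambda^{400},\qquad \delta:=\Lambda^{-80}.
\]

A \emph{forest} on $\Omega\subseteq[N]$ is a family of $N$ decision trees, indexed by $[N]$, that query a function $f:\Omega\to[N]$. Each tree has depth at most $3T$, and no root-to-leaf path queries a point twice. Given $f$, \emph{run $a$} is the sequence of points queried by tree $a$, and $Q(a)$ is the set of these points. For $z\in\Omega$, define
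\[
C(z):=\{x\in\Omega\mid z\in Q(f(x))\}.
\]

\begin{definition}[Regular Function]
Fix a forest on $\Omega$ and a set $Z\subseteq\Omega$. A function $f:\Omega\to[N]$ is \emph{regular} if the following hold.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item There is a set $V\subseteq\Omega$ with $|V|\ge\eps N/4$ such that $f$ is injective on $V$ and $x\in Q(f(x))$ for every $x\in V$.
\item Every $z\in\Omega$ lies in at least $T$ and at most $\Lambda T$ runs, and $|C(z)|\le\Lambda T$.
\item Every run contains at most $\Lambda^9$ points of $Z$. Moreover, whenever $|Q(a)\cap Q(y)|\ge b$, one of the first $b$ points of $Q(a)$ that run $y$ queries lies in $Z$.
\end{enumerate}
\end{definition}

Condition (R1) says that the forest inverts many values. The other two conditions can be arranged at almost no cost.

\begin{lemma}\label{lem:reduction}
If there is an $(S,T)$-inverter with coverage at least $\eps$, then there are sets $Z\subseteq\Omega\subseteq[N]$ and a forest on $\Omega$ for which a uniformly random $f:\Omega\to[N]$ is regular with probability at least $\eps2^{-S-2}$.
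\end{lemma}

\begin{theorem}\label{thm:rare}
There is an absolute constant $c'>0$ such that for every $\Omega$, $Z$ and forest on $\Omega$, a uniformly random $f:\Omega\to[N]$ is regular with probability at most $2^{-c'\eps(N/T)\log^2\Lambda}$.
\end{theorem}

\paragraph{Proof outline for Theorem~\ref{thm:rare}.}
Yao's argument erases $f$ on a set $A$ such that, for each $x\in A$, run $f(x)$ reaches $x$ before any other point of $A$. A decoder that is told the set $f(A)$ can then match values to points, which saves $\log(|A|!)$ bits. In general, such a set has only $O(N/T)$ elements, because the runs may form clusters that all read the same points. We get past this in three steps.

First, we associate with $x$ some run $a$ that passes through $x$, and we cut run $f(x)$ short before it overlaps much with run $a$. The shortened runs do not cluster, and this lets us erase $\Omega(\eps(N/T)\log\Lambda)$ points (Section~\ref{sec:free}). A shortened run may no longer reach $x$. However, it either reaches a point that run $a$ queried just before $x$, or it reaches a \emph{label} in $Q(a)\cap Z$. There are few labels, so typically many of the points that run $a$ queries just after $x$ have the same label as $x$.

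Second, we show that this behavior is specific to the correct position of $f(x)$. If we feed $f(x)$ to a run at a typical wrong position, then the next queries of that run rarely share the label of $x$ (Section~\ref{sec:detours}). Collisions feed old values to new runs all the time, so otherwise the runs would be drawn into a small set of points, which (R2) forbids.

Third, the decoder uses this test to rule out all but a $\Lambda^{-\Omega(1)}$ fraction of the positions for a typical erased value. This saves $\Omega(\log\Lambda)$ bits per erased point (Section~\ref{sec:encoding}).

\paragraph{Preliminaries.} We use the following standard tail bounds.

\begin{proposition}\label{prop:tails}
If $\xi$ is a binomial random variable with mean at most $\mu$, then $\Pr[\xi\ge2\mu]\le e^{-\mu/3}$, and $\Pr[\xi\ge r]\le2^{-r}$ for all $r\ge6\mu$. The probability that $3s$ fair coins show at least $2s$ tails is at most $e^{-s/6}$.
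\end{proposition}

\subsection{Proof of Theorem~\ref{thm:general}}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Fix the shared random string so that the coverage is still at least $\eps$. With probability at least $\eps/2$ over $f$, at least $\eps N/2$ values are inverted. Hence there is a set $\mathcal F$ of such functions that have the same advice and make up at least an $\eps2^{-S-1}$ fraction of all functions.

Let tree $a$ simulate the query algorithm with this advice on the value $a$, then query its output, and then query $a+1,\dots,a+T$ modulo $N$. Repeated queries are skipped. This is a forest on $[N]$ in which every point lies in at least $T$ runs.

Let $h=\floor{\eps N/(28T)}\ge\eps N/(30T)$. Choose $a_1,\dots,a_h,x_1,\dots,x_h\in[N]$ uniformly and independently. Independently, let $Z_0$ contain each point with probability $\Lambda/b$. Given $f$, define
\[
H:=\bigcup_{i=1}^h\big(Q(a_i)\cup\{x_i\}\cup Q(f(x_i))\big),\qquad\text{so that}\qquad|H|\le7hT\le\eps N/4 .
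\]
Put $\Omega=[N]\setminus H$ and $Z=Z_0\cap\Omega$. Hardwiring $f|_H$ into the trees gives a forest on $\Omega$, whose runs are the old runs with the points of $H$ removed.

We claim that for each $f\in\mathcal F$, the restriction $f|_\Omega$ is regular with probability at least $1/2$. For (R1), take the outputs on the inverted values and remove $H$. A point that violates one of the upper bounds in (R2) in the original forest stays outside $H$ with probability at most $(1-\Lambda T/N)^h\le e^{-\eps\Lambda/30}$. For (R3), condition on $H$. A run contains at most $3\Lambda^8$ points of $Z$ in expectation, so it contains more than $\Lambda^9$ with probability at most $2^{-\Lambda^9}$. Any $b$ given points avoid $Z$ with probability at most $e^{-\Lambda}$. The claim follows from \eqref{eqn:params} and a union bound over at most $3N^2$ events.

Now fix the $a_i$, the $x_i$ and $Z_0$ so that $f|_\Omega$ is regular for at least half of $\mathcal F$. The pair $(H,f|_H)$ is the transcript of a deterministic query algorithm. Conditioned on this transcript, a uniformly random $f$ is therefore uniform on $\Omega$. By averaging, for some transcript the conditional probability of regularity is at least $\eps2^{-S-2}$.
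\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemma~\ref{lem:reduction} and Theorem~\ref{thm:rare} give
\[
S+2+\log(1/\eps)\ge c'\eps(N/T)\log^2\Lambda .
\]
By \eqref{eqn:params}, we have $\eps N/T\ge\Lambda$ and $1/\eps\le\Lambda$, so $S$ is at least half of the right side. Finally, $\log\Lambda=\Omega(\log L)$.
\end{proof}

It remains to prove Theorem~\ref{thm:rare}. From now on, $\Omega$, $Z$ and the forest are fixed. For each regular $f$, we also fix a set $V$ as in (R1).

\section{Shortened Runs and Free Sets}
\label{sec:free}

A \emph{batch} is a set $B\subseteq[N]$ of indices of runs. It is \emph{sparse} for $f$ if $|B|\le N/(3T)$ and every point lies in at most $\Lambda$ runs of $B$. A point $x$ is \emph{private} if it lies in exactly one run of $B$, which we denote by $a(x)$.

Let $f$ be regular, and let $x\in V\cap Q(a)$. Define $P(a,x)$ to consist of $x$ and the $\ell$ points immediately before $x$ in run $a$, or all earlier points if there are fewer than $\ell$. The \emph{shortened run} $R(a,x)$ is the initial part of run $f(x)$, up to and including its first point in
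\[
P(a,x)\cup\big(Q(a)\cap Z\big).
\]
Such a point exists because $x\in Q(f(x))$. We also view $R(a,x)$ as a set. By (R3),
\begin{equation}\label{eqn:overlap}
|R(a,x)\cap Q(a)|\le b .
\end{equation}
Given a batch, let $W$ be the set of private points of $V$. For $x\in W$, we abbreviate $P(x)=P(a(x),x)$ and $R(x)=R(a(x),x)$.

\begin{definition}[Free Set]
A set $A\subseteq W$ is \emph{free} if $R(x)\cap A\subseteq\{x\}$ for every $x\in A$. The number of free sets of size $k$ is denoted by $i_k$.
\end{definition}

Subsets of free sets are free. We will find free sets with the following result.

\begin{theorem}[Alon~\cite{Alon96}]\label{thm:alon}
Suppose that a graph has $n$ vertices and average degree $t\ge1$, and that the neighborhood of every vertex induces an $r$-colorable graph. Then it has an independent set of size $\Omega\big(\frac{n\log t}{t\log(r+1)}\big)$, where the implied constant is absolute.
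\end{theorem}

Consequently, there is an absolute constant $0<c_0\le1$ such that for $d\ge3$, a graph with maximum degree at most $d$ and bipartite neighborhoods has an independent set of size at least $c_0n(\log d)/d$. Indeed, $(\log t)/t$ is decreasing for $t\ge3$, and Tur\'an's theorem handles $t<3$. Set
\[
w:=2\floor{\frac{c_0\,\eps N\log\Lambda}{800\,T}}\qquad\text{and}\qquad\lambda:=\frac{T}{\Lambda^{15}} .
\]
For every integer $k$ with $w/2\le k\le w$, \eqref{eqn:params} implies that
\begin{equation}\label{eqn:k}
\frac{3N}{\Lambda T}\le k\le\frac{\Lambda N}{T}\qquad\text{and}\qquad\binom Nk\le\Big(\frac{eN}{k}\Big)^k\le(\Lambda T)^k .
\end{equation}

\begin{lemma}\label{lem:free}
Let $f$ be regular, and let $B$ contain each index independently with probability $p_1:=1/(\Lambda^2T)$. With probability at least $1/(2N)$, the batch $B$ is sparse and there is an integer $k$ with
\begin{equation}\label{eqn:free}
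w/2<k\le w,\qquad i_k\ge\lambda^k,\qquad i_k\ge\lambda\cdot i_{k-1}.
\end{equation}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:free}}

Let $g=\ceil{T/\Lambda^3}$. By (R2), at least $g$ runs pass through each $x\in V$. Let $G(x)$ consist of $g$ such runs $a$ for which $R(a,x)$ is shortest. Suppose that $a\in G(x)$, and that a run $a'\notin G(x)$ passes through $x$. Both $R(a,x)$ and $R(a',x)$ are initial parts of run $f(x)$, so $R(a,x)\subseteq R(a',x)$. Then \eqref{eqn:overlap} gives $|R(a,x)\cap Q(a')|\le b$. Hence, for every $a\in G(x)$,
\begin{equation}\label{eqn:codegree}
\sum_{a'\,:\,x\in Q(a')}|R(a,x)\cap Q(a')|\le g\cdot3T+\Lambda T\cdot b\le\frac{4T^2}{\Lambda^3}.
\end{equation}

Independently of $B$, let $X$ contain each point with probability $p_2:=\Lambda^3/g\le\Lambda^6/T$. Note that $gp_1p_2=\Lambda/T$. Consider the directed graph whose vertices are the pairs $(a,x)$ with $x\in V\cap X$ and $a\in G(x)\cap B$. It has an arc $(a,x)\to(a',x')$ whenever $x'\in R(a,x)\setminus\{x\}$. The expected number of vertices is $n_0:=|V|\Lambda/T$. We bound four more expectations.
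\begin{enumerate}[label=(\roman*)]
\item The expected number of vertices $(a,x)$ for which $x$ is not private is at most $n_0\cdot\Lambda Tp_1=n_0/\Lambda$, by (R2).
\item The expected number of arcs with $a=a'$ is at most $n_0\cdot bp_2\le2n_0/\Lambda$, by \eqref{eqn:overlap}.
\item The expected number of arcs with $a\ne a'$ is at most $n_0\cdot3T\cdot gp_1p_2=3\Lambda n_0$.
\item A \emph{transitive triangle} consists of vertices $v_j=(a_j,x_j)$ with arcs $v_1\to v_2$, $v_1\to v_3$ and $v_2\to v_3$. Its three points are distinct. Moreover, $x_2\in Q(f(x_1))$ and $x_3\in R(a_2,x_2)\cap Q(f(x_1))$. Since $f$ is injective on $V$, \eqref{eqn:codegree} leaves at most $4T^2/\Lambda^3$ choices of $(x_1,x_3)$ for each $v_2$. The expected number of transitive triangles with $a_1,a_2,a_3$ distinct is thus at most
\[
n_0\cdot\frac{4T^2}{\Lambda^3}\cdot(gp_1p_2)^2=\frac{4n_0}{\Lambda}.
\]
\end{enumerate}
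Delete the vertices in (i), one endpoint of each arc in (ii), and one vertex of each triangle counted in (iv). Also delete every vertex that is incident to more than $24\Lambda$ of the arcs in (iii). In expectation, at least $n_0(1-7/\Lambda-1/4)\ge n_0/2$ vertices remain.

The remaining graph has no transitive triangle. So the out-neighbors of a vertex span no arc, and neither do its in-neighbors. The underlying undirected graph therefore has bipartite neighborhoods, and its maximum degree is at most $24\Lambda$. The remaining vertices have distinct private points, and the points of an independent set form a free set. Let $m$ be the size of the largest free subset of $X$. By Theorem~\ref{thm:alon},
\[
\E[m]\ge c_0\cdot\frac{n_0}{2}\cdot\frac{\log\Lambda}{24\Lambda}\ge\frac{c_0\,\eps N\log\Lambda}{192\,T}\ge2w .
\]
Since $m\le N$, we get $\Pr[m\ge w]\ge w/N\ge2/N$. Thus, with probability at least $1/N$ over $B$, we have $\Pr_X[m\ge w]\ge1/N$. On the other hand, $\Pr_X[m\ge w]\le i_wp_2^w$ by a union bound. For these batches,
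\[
i_w\ge\frac1N\Big(\frac{T}{\Lambda^6}\Big)^w\ge\Big(\frac{T}{\Lambda^7}\Big)^w .
\]
By \eqref{eqn:k}, $i_{w/2}\le(\Lambda T)^{w/2}$, and so $i_w/i_{w/2}\ge\lambda^{w/2}$. Hence some $k$ with $w/2<k\le w$ satisfies $i_k\ge\lambda i_{k-1}$. For the largest such $k$, we have $\lambda^{w-k}i_k\ge i_w\ge\lambda^w$, which gives \eqref{eqn:free}.

Finally, $\E|B|=N/(\Lambda^2T)$, and each point lies in at most $1/\Lambda$ runs of $B$ in expectation. By Proposition~\ref{prop:tails}, $B$ fails to be sparse with probability at most $2^{-N/(3T)}+N2^{-\Lambda}\le1/(2N)$. \qed

\section{Detours in a Random Function}
\label{sec:detours}

We next study what a run does after it receives a wrong answer. This section does not assume that $f$ is regular.

\begin{definition}[Detour]
Let $x\in Q(a)$ and $y\in[N]$. Follow run $a$ until it queries $x$, answer this query with $y$, and answer all later queries according to $f$. The \emph{detour} $D(a,x,y)$ is the set of the first $\ell$ points queried after $x$, or all of them if there are fewer than $\ell$. If $x$ is private, we write $D(x,y)=D(a(x),x,y)$.
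\end{definition}

Since trees do not repeat queries, $D(a,x,y)$ does not contain $x$, and it can be computed without knowing $f(x)$. The following lemma says that the values seen by one run cannot steer the other runs into a small set. The sets in it may depend on $f$ arbitrarily.

\begin{lemma}\label{lem:detour}
Fix a batch $B$ with $|B|\le N/(3T)$. All but a $2^{-N/\Lambda^{600}}$ fraction of the functions $f:\Omega\to[N]$ have the following property. Suppose that $B$ is sparse for $f$, that $W$ is a set of private points on which $f$ is injective, and that $C_a\subseteq\Omega$ has size at most $\Lambda^{10}T$ for each $a\in B$. Then at most $4\delta N^2$ pairs $(x',x)\in W\times W$ satisfy
\[
|D(x',f(x))\cap C_{a(x)}|\ge\delta\ell .
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:detour}}

Let $q=\Lambda^{500}$ and $\theta=2/q$. Fix a partition of $B$ into $q$ groups, each with at most $\theta N/(3T)$ runs. The runs of a group make at most $\theta N$ queries in total.

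Consider one group $I$, and let $Y$ be the set of answers that its runs receive. For a set $C\subseteq\Omega$ and a private point $x$ with $a(x)\notin I$, define
\[
\phi(x):=\frac1N\cdot\big|\{y\in Y\mid|D(x,y)\cap C|\ge\delta\ell\}\big| .
\]
Set $\phi(x)=0$ for all other points. Note that $\phi(x)\le\theta$. We say that $I$ \emph{fails} for $f$ if $B$ is sparse for $f$ and there is a set $C$ with
\begin{equation}\label{eqn:fail}
|C|\le\Lambda^{10}\theta N\qquad\text{and}\qquad\sum_x\phi(x)>\delta\theta N .
\end{equation}

If no group fails, then $f$ has the required property. To see this, count the pairs $(x',x)$ in the lemma with $a(x)\in I$, using $C=\bigcup_{a\in I}C_a$. At most $\theta^2N^2$ of them have $a(x')\in I$. Since $f$ is injective on $W$, at most $N\sum_{x'}\phi(x')\le\delta\theta N^2$ of them have $a(x')\notin I$. The sum over all groups is at most $2(\theta+\delta)N^2\le4\delta N^2$.

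It remains to bound the probability that a fixed group $I$ fails. We use the experiment in Figure~\ref{fig:experiment}, which does not depend on $C$. A point is \emph{opened} once the experiment has read its value under $f$. Let $K=\Lambda^{200}$ and $s=\floor{\delta\theta N/32}$.

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
Execute the runs of $I$, which determines $Y$. Then execute the runs of $B\setminus I$ one at a time. Whenever the current run $a$ is about to query an unopened point $x$, perform the following \emph{trial}.
\begin{enumerate}[itemsep=1pt]
\item Toss a fair coin. On heads, the trial is \emph{real} and $y:=f(x)$. On tails, the trial is \emph{fake} and $y$ is a fresh uniformly random value.
\item If $y\in Y$, the trial is \emph{active}. In this case compute its detour $D(a,x,y)$, which opens all points of the detour.
\item A point is \emph{crowded} if it lies in the detours of at least $K$ earlier active trials. An active trial is a \emph{hit} if its detour contains at least $\delta\ell/2$ crowded points.
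\item Read $f(x)$, and continue run $a$ with this answer.
\end{enumerate}
\end{minipage}}
\caption{The experiment for a group $I$.}
\label{fig:experiment}
\end{figure}

Call an outcome of the experiment \emph{unusual} if
\begin{enumerate}[label=(\alph*)]
\item there are more than $2\theta N$ active trials, or
\item there are at least $2s$ fake hits and at most $s$ real hits.
\end{enumerate}

\begin{lemma}\label{lem:usual}
If $f$ is uniformly random, then the outcome is unusual with probability at most $e^{-\theta N/3}+e^{-s/6}$.
\end{lemma}

\begin{lemma}\label{lem:unusual}
For every fixed $f$ for which $I$ fails, the outcome is unusual with probability at least $1/2$.
\end{lemma}

By these two lemmas, the probability that some group fails is at most $2q(e^{-\theta N/3}+e^{-s/6})$. This is at most $2^{-N/\Lambda^{600}}$, because $s=\floor{N/(16\Lambda^{580})}$ and $N\ge\Lambda^{2000}$. So Lemma~\ref{lem:detour} follows once we prove them.

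\begin{proof}[Proof of Lemma~\ref{lem:usual}]
Condition on the history of the experiment up to the start of a trial at $x$. The values of the unopened points are independent and uniform. Consider the tuple that consists of $y$ and the values of the unopened points other than $x$. This tuple is uniformly distributed for either result of the coin, so it is independent of the coin. Together with the history, it determines whether the trial is active and whether it is a hit, because the detour does not query $x$.

It follows that each trial is active with conditional probability $|Y|/N\le\theta$. There are at most $N$ trials, so the number of active trials is stochastically dominated by a binomial with mean $\theta N$. Hence (a) has probability at most $e^{-\theta N/3}$.

It also follows that the coin remains fair when we condition on the history and on the trial being a hit. Therefore the coins of the successive hits, extended by fresh coins when the experiment ends, form a sequence of independent fair coins. If (b) holds, then at least $2s$ of the first $3s$ coins of this sequence are tails. This has probability at most $e^{-s/6}$.
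\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unusual}]
Fix $f$ and a set $C$ that satisfies \eqref{eqn:fail}. Call a trial \emph{rich} if it is fake and active, its point is private, and its detour contains at least $\delta\ell$ points of $C$. Given the history, a trial at $x$ is rich with probability $\phi(x)/2$. Let $\rho$ be the number of rich trials, and let $\Phi$ be the sum of $\phi(x)$ over all trials. Since $1-\phi(x)/4\le e^{-\phi(x)/4}$, induction over the trials gives $\E[2^{-\rho}e^{\Phi/4}]\le1$. By Markov's inequality, the event
\begin{equation}\label{eqn:few-rich}
\Phi\ge\delta\theta N/2\quad\text{and}\quad\rho\le\delta\theta N/8
\end{equation}
has probability at most $(2/e)^{\delta\theta N/8}\le1/2$. We show that if neither \eqref{eqn:few-rich} nor (a) holds, then (b) holds.

As (a) does not hold, the detours of the active trials have total size at most $2\theta N\ell$. A point with $\phi(x)>0$ is private and belongs to a run outside $I$, so it receives a trial unless a detour has opened it. Using $4\theta\ell\le\delta$, we obtain
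\[
\Phi\ge\delta\theta N-2\theta N\ell\cdot\theta\ge\delta\theta N/2 .
\]
Hence $\rho>\delta\theta N/8$. The detour of a rich trial that is not a hit contains at least $\delta\ell/2$ points of $C$ that are not yet crowded. Each point can be counted in this way at most $K$ times. So the number of rich trials that are not hits is at most
\[
\frac{2K|C|}{\delta\ell}\le2\Lambda^{-110}\theta N\le\frac{\delta\theta N}{16}.
\]
Thus there are at least $\delta\theta N/16\ge2s$ fake hits.

Now consider a real active trial. Its detour consists of the next points of the current run. It opens all of them, so the next trial of this run takes place after the detour. Therefore, the detours of the real active trials of run $a$ are disjoint subsets of $Q(a)$. Since $B$ is sparse, each point lies in the detours of at most $\Lambda$ real active trials. At most $2\theta N\ell/K$ points ever become crowded, and each hit contains at least $\delta\ell/2$ of them. The number of real hits is thus at most
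\[
\Lambda\cdot\frac{2\theta N\ell}{K}\cdot\frac{2}{\delta\ell}=4\Lambda^{-119}\theta N\le s . \qedhere
\]
\end{proof}

\begin{remark}[Permutations]
Lemma~\ref{lem:usual} is the step that distinguishes functions from permutations. If $f$ is a permutation, then the value of an unopened point never lies in $Y$, so no real trial is active. Lemma~\ref{lem:detour} itself is false for trees that iterate a permutation: a run that is fed the value $f(x)$ simply continues along the chain through $x$.
\end{remark}

\section{Encoding a Regular Function}
\label{sec:encoding}

We now combine the two previous sections. Call a pair $(f,B)$ \emph{$k$-good} if $f$ is regular, $B$ is sparse for $f$, the inequalities \eqref{eqn:free} hold for $k$, and $f$ has the property in Lemma~\ref{lem:detour}.

\begin{lemma}\label{lem:encoding}
Fix a batch $B$ and an integer $k$ with $w/2<k\le w$. There is a decoder that takes a set $A\subseteq\Omega$ of size $k$, the restriction $f|_{\Omega\setminus A}$, and one of at most $(4eN/\Lambda^{18})^k$ messages, with the following guarantee. If $(f,B)$ is $k$-good, then for at least $\lambda^k/2$ sets $A$, some message makes the decoder output $f|_A$.
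\end{lemma}

\subsection{Proof of Theorem~\ref{thm:rare}}

Fix $B$ and $k$, and let $f$ be uniformly random. For a fixed set $A$ of size $k$, the restriction $f|_A$ is independent of $f|_{\Omega\setminus A}$. So the probability that some message decodes to $f|_A$ is at most $(4e/\Lambda^{18})^k$. By \eqref{eqn:k}, the expected number of sets $A$ for which this happens is at most
\[
(\Lambda T)^k\cdot(4e/\Lambda^{18})^k=\lambda^k\cdot(4e/\Lambda^2)^k .
\]
By Lemma~\ref{lem:encoding} and Markov's inequality, $(f,B)$ is $k$-good with probability at most $2(4e/\Lambda^2)^k\le\Lambda^{-k}$.

Now choose $B$ at random as in Lemma~\ref{lem:free}, independently of $f$. If $f$ is regular and the conclusion of that lemma holds, then either $f$ is one of the exceptions in Lemma~\ref{lem:detour}, or $(f,B)$ is $k$-good for some $k>w/2$. Hence
\[
\frac{1}{2N}\cdot\Pr[f\text{ is regular}]\le2^{-N/\Lambda^{600}}+\sum_{k>w/2}\Lambda^{-k}\le2\Lambda^{-w/2},
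\]
where we used $w\log\Lambda\le\Lambda^2N/T\le N/\Lambda^{600}$. Since $w\ge\Lambda\ge\log^2N$, the probability that $f$ is regular is at most $4N\Lambda^{-w/2}\le\Lambda^{-w/4}$. The theorem follows because $w=\Omega(\eps(N/T)\log\Lambda)$. \qed

\subsection{Proof of Lemma~\ref{lem:encoding}}

Let $(f,B)$ be $k$-good, and recall that $W$ is the set of private points of $V$. For $x\in W$, let $z(x)$ be the last point of $R(x)$. We say that $x$ is \emph{returning} if $z(x)\in P(x)$. Otherwise $x$ is \emph{labeled}, with label $z(x)$. By the definition of $R(x)$, a labeled point satisfies
\begin{equation}\label{eqn:labeled}
z(x)\in Q(a(x))\cap Z\qquad\text{and}\qquad R(x)\cap P(x)=\emptyset .
\end{equation}
For $x',x\in W$, we say that $x'$ \emph{fits} $x$ if either
\begin{itemize}
\item $x$ is returning and $Q(f(x))\cap P(x')\ne\emptyset$, or
\item $x$ is labeled and $|D(x',f(x))\cap C(z(x))|\ge\delta\ell$.
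\end{itemize}
These will be the only positions $x'$ that the decoder considers for the value $f(x)$.

\paragraph{Few pairs fit.}
Since $B$ is sparse, each point lies in $P(x')$ for at most $\Lambda(\ell+1)$ points $x'\in W$. So at most $3T\Lambda(\ell+1)\le\delta N$ points fit a given returning point. For labeled points, apply Lemma~\ref{lem:detour} with
\[
C_a=\bigcup_{z\in Q(a)\cap Z}C(z),
\]
which has size at most $\Lambda^{10}T$ by (R2) and (R3). Altogether, there are at most $5\delta N^2$ pairs in which $x'$ fits $x$. Call $x'$ \emph{popular} if it fits more than $\Lambda^{-62}N$ points. At most $5\Lambda^{-18}N$ points are popular.

\paragraph{Choosing the erased set.}
Let $A'\subseteq W$ have size $k-1$. A point $x\in W$ is \emph{bad} for $A'$ if one of the following holds.
\begin{enumerate}[label=(B\arabic*)]
\item The point $x$ is popular.
\item More than $\Lambda^{-45}k$ points of $A'$ fit $x$ and are not popular.
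\item The set $D(x,f(x))$ intersects $A'$.
\item The point $x$ is labeled and $R(x)\cap A'=\emptyset$, but fewer than $\delta\ell$ labeled points $u\in W\cap D(x,f(x))$ satisfy $z(u)=z(x)$ and $R(u)\cap A'=\emptyset$.
\end{enumerate}
We claim that each condition holds for at most $\Lambda^{-17}N$ points, whatever $A'$ is. We have already seen this for (B1). The points of $A'$ that are not popular account for at most $k\Lambda^{-62}N$ fitting pairs, which gives the bound for (B2). The set $D(x,f(x))$ consists of the next points of run $a(x)$, and the points of $A'$ are private. So (B3) holds for at most $\ell k\le\Lambda^{401}N/T$ points.

For (B4), split each run of $B$ into blocks of $\ell$ consecutive points, where the last block may be shorter. There are at most $2N/\ell$ blocks, and at most $\Lambda^9$ labels occur in each. Fix a block and a label, and list in order the labeled points $u$ of the block that have this label and satisfy $R(u)\cap A'=\emptyset$. Only the last $\delta\ell$ points of the list can satisfy (B4). So (B4) holds for at most $2\delta\Lambda^9N$ points, which proves the claim.

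It follows that there are at most $4\Lambda^{-17}N\cdot i_{k-1}$ pairs $(A,x)$ in which $A$ is a free set of size $k$ and $x\in A$ is bad for $A\setminus\{x\}$. By \eqref{eqn:k} and \eqref{eqn:free}, the average number of such points $x$ in a free set of size $k$ is at most
\[
\frac{4N}{\Lambda^{17}\lambda}=\frac{4N}{\Lambda^2T}\le\frac k4 .
\]
Hence, for at least $i_k/2\ge\lambda^k/2$ free sets $A$ of size $k$, the set
\[
A_1:=\{x\in A\mid x\text{ is not bad for }A\setminus\{x\}\}
\]
has size at least $k/2$. Fix such a set $A$. We show how to encode $f|_A$.

\paragraph{The test.}
Let $Q_A(y)$ be the initial part of run $y$, up to and including its first point in $A$, or the whole run if it avoids $A$. It can be computed from $A$ and $f|_{\Omega\setminus A}$. For $x\in A$, we have $R(x)\subseteq Q_A(f(x))$, because $A$ is free and $x$ can occur in $R(x)$ only as its last point.

For $y=f(x)$ with $x\in A_1$, define an index $j(y)\in\{0,\dots,\Lambda^9\}$ as follows. If $x$ is returning, then $j(y)=0$. Otherwise, $j(y)$ is such that $z(x)$ is the $j(y)$-th point of $Z$ in $Q_A(y)$. We say that $x'\in A$ \emph{passes the test for $y$} in the following two cases.
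\begin{itemize}
\item We have $j(y)=0$, and $Q_A(y)$ intersects $P(x')$.
\item We have $j(y)\ge1$, the detour $D(x',y)$ avoids $A$, and $z\in Q_A(f(u))$ for at least $\delta\ell$ points $u\in D(x',y)$, where $z$ is the $j(y)$-th point of $Z$ in $Q_A(y)$.
\end{itemize}
The test can be evaluated from $y$, $j(y)$, $A$, $f|_{\Omega\setminus A}$, and the execution of run $a(x')$ up to the moment when it queries $x'$. If $x'$ passes the test for $f(x)$, then $x'$ fits $x$.

We claim that every $x\in A_1$ passes the test for $f(x)$. If $x$ is returning, then $z(x)$ lies in both $Q_A(f(x))$ and $P(x)$. Suppose that $x$ is labeled. The set $D(x,f(x))$ does not contain $x$, and (B3) does not hold, so it avoids $A$. Since $A$ is free and (B4) does not hold, there are at least $\delta\ell$ labeled points $u\in W\cap D(x,f(x))$ such that $z(u)=z(x)$ and $R(u)$ avoids $A\setminus\{x\}$. Each such $u$ is private, so $a(u)=a(x)$ and $x\in P(u)$. By \eqref{eqn:labeled}, $R(u)$ avoids $x$ as well. Thus $z(x)\in R(u)\subseteq Q_A(f(u))$, which proves the claim.

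\paragraph{The message.}
Execute the runs of $B$ in increasing order of index. Each point of $A$ is queried exactly once, and this orders $A$. For $y=f(x)$ with $x\in A_1$, let $r(y)$ be the number of points of $A_1$, up to and including $x$, that pass the test for $y$. No point of $A_1$ is popular, and $x$ does not satisfy (B2). Therefore,
\[
1\le r(y)\le\Lambda^{-45}k+1\le2\Lambda^{-45}k .
\]
Recall that $f$ is injective on $A$. The message consists of
\begin{enumerate}
\item the set $f(A)$, and the set $A_1$ as a subset of $A$;
\item for each $x\in A\setminus A_1$, the position of $f(x)$ within $f(A)$; and
\item for each remaining value $y\in f(A)$, in increasing order, the pair $(j(y),r(y))$.
\end{enumerate}
There are $k$ choices for each entry in the second part, and at most $4\Lambda^{-36}k$ choices for each entry in the third part. Since $|A_1|\ge k/2$, the number of possible messages is at most
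\[
\binom Nk\cdot2^k\cdot k^k\cdot(4\Lambda^{-36})^{k/2}\le\Big(\frac{4eN}{\Lambda^{18}}\Big)^k .
\]

\paragraph{The decoder.}
The first two parts of the message determine the set $f(A_1)$ and the values of $f$ on $A\setminus A_1$. The decoder keeps a counter for each $y\in f(A_1)$, initially zero, and executes the runs of $B$ in order. When a run queries a point $x'\in A_1$, the decoder knows the execution so far. It can therefore evaluate the test at $x'$ for every $y\in f(A_1)$, and it increments the counters of the values whose tests $x'$ passes.

Each $x\in A_1$ passes the test for $f(x)$, so the counter of $f(x)$ first reaches $r(f(x))$ exactly when $x$ is queried. Hence there is a unique value $y$ whose counter first reaches $r(y)$ at $x'$, namely $y=f(x')$. The decoder answers the query with this value and continues. When all runs of $B$ have been executed, it knows $f|_A$. This procedure uses only the forest, $Z$, $B$ and the decoder's inputs. On inputs for which some step is undefined, the decoder outputs nothing. \qed

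\end{document}
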